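\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{note}[thm]{Note}
\numberwithin{equation}{section}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
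\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title[Miyaoka-Yau Inequalities in Every Degree]
{Bogomolov-Gieseker and Miyaoka-Yau Inequalities in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a canonically polarized $n$-fold with nef cotangent bundle
satisfies a sharp Miyaoka-Yau type inequality in each degree
$2\le k\le n$. Ball quotients attain equality in all degrees, and when the
cotangent bundle is ample, equality in any one degree characterizes them.
We also prove Bogomolov-Gieseker type inequalities in every degree, without
error term, for nef semistable bundles on any projective manifold. Both
results come from a growth estimate for sections, applied in large
characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

The Bogomolov-Gieseker (B-G for short) inequality bounds the second Chern
class of a semistable bundle, and it is exact for projectively flat
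bundles. Much effort has gone into finding inequalities of this kind for
the higher Chern classes. Bayer, Macr\`i and Toda conjectured one for
$\ch_3$ of tilt stable complexes in \cite{BMT}. Maciocia and Piyaratne
proved it for principally polarized abelian threefolds of Picard rank one
(see \cite{MP}), and it holds on all abelian threefolds (see \cite{BMS}),
but it fails on some other threefolds (see \cite{Sch}). Building on the
existence of stability conditions on all projective manifolds (see
\cite{LiC}), Li, Liu, Perry and Zhao have shown that it always holds after
adding an error term depending on the polarized variety (see \cite{LLPZ}).

The best known relative of the B-G inequality is the Miyaoka-Yau (M-Y for
short) inequality
\[
\left(2(n+1)c_2(X)-nc_1(X)^2\right)K^{n-2}\ge 0
\]
for an $n$-fold $X$ with ample canonical class $K$ (see \cite{Miy,Yau}).
It is the B-G inequality of the Higgs bundle $\OO\oplus\Omega_X$ (see
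\cite{Sim}), and equality holds exactly for ball quotients. So a theory of
higher B-G inequalities ought to produce inequalities for
$c_3(X),\ldots,c_n(X)$ which are exact for every ball quotient. The
geography of Chern numbers has been studied from several directions.
Bounds on the Chern ratios can be found in \cite{Hunt,CL,DS,LZ}. If
$\Omega_X$ is nef then its Schur classes are non-negative (see
\cite{DPS}), but on a ball quotient they are strictly positive. P.~Li's
inequalities for K\"ahler hyperbolic manifolds are attained by certain
special ball quotients (see \cite{LiP}). M\"uller has characterized ball
quotients by their Chern numbers (see \cite{Mul}).

In this paper we find such inequalities in all degrees for manifolds with
nef cotangent bundle. These include the submanifolds of abelian varieties
and the projective manifolds with a K\"ahler metric of non-positive
bisectional curvature. Let $s_k$ be the Segre classes of $\Omega_X$,
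normalized by $s_1=K$. We show that
\[
k(n+1)\,s_kK^{n-k}\ \le\ (n+k)\,s_{k-1}K^{n-k+1}
\qquad\text{for } 2\le k\le n,
\]
and that equality holds if and only if $X$ is a ball quotient or both sides
vanish (see Theorem \ref{main}). For $k=2$ this is the M-Y inequality. For
$k=n$ it defines a facet of the closed convex hull of the possible Segre
ratios (see Example \ref{sharp}). In each degree the inequality is one
member of a family indexed by the dominant weights of $\GL(n+1)$. For a
threefold, two members of the family give
\[
K^3-60\,\chi(\omega_X)\ \le\ -e(X)\ \le\ 36\,\chi(\omega_X)-\tfrac12K^3 ,
\]
and eliminating the Euler number $e(X)$ gives back the M-Y inequality
$K^3\le 64\chi(\omega_X)$ (see Corollary \ref{three}). There is also a
logarithmic version, and a twisted version which applies to every
canonically polarized manifold (see Theorem \ref{logthm}). The same
argument proves exact B-G type inequalities in every degree for semistable
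bundles on an arbitrary projective manifold, in terms of a twist which
makes the bundle nef (see Theorem \ref{BG}).

The proof has two parts. The first is an elementary estimate for the growth
of $h^0(G(d))$ in $d$, for a vector bundle $G$ whose slopes on one curve
are bounded. Applied to large Schur powers of a nef bundle, it compares the
characteristic numbers of two consecutive degrees. It cannot usefully be
applied to $\OO\oplus\Omega_X$, which is unstable as a bundle. So in the
second part we reduce modulo $p$ and use the extension of $F^*\Omega_X$ by
$\OO$ which obstructs the lifting of Frobenius. This bundle inherits
positivity from $\Omega_X$, while its instability on a general curve is
bounded independently of $p$. It comes from the work of Deligne and Illusie
\cite{DI} and of Ogus and Vologodsky \cite{OV}, and its use for the
classical M-Y inequality is due to Langer \cite{Lan}.

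The closest earlier result for bundles that we know of is due to H.~Sun. He
bounded the higher Chern characters of semistable sheaves, under the
stronger hypothesis of Frobenius semipositivity, by estimating global
sections (see \cite{SunH}). In \cite{PRT} higher characteristic classes
enter the B-G inequality in a different way, as polarizations. Our results
have two limitations. The untwisted inequalities are false without a
positivity hypothesis (see Example \ref{sextic}), and they do not give a
lower bound for $|e(X)|$ in terms of $K^n$ alone.

\section*{Notation}
\begin{enumerate}[(i)]
\item $X$ is a smooth connected projective variety of dimension $n\ge2$
over an algebraically closed field. In characteristic $p$ the absolute
Frobenius is denoted by $F$.

\item For a partition $\nu$, $s_\nu$ is the Schur polynomial and $s_\nu(E)$
is its value on the Chern roots of a vector bundle $E$. So
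$s_k(E):=s_{(k)}(E)$ is given by $\sum s_k(E)=c(E^*)^{-1}$. If $\rk E=r$,
then $\Delta(E):=2rc_2(E)-(r-1)c_1(E)^2$.

\item For a $\Q$-divisor $B$, the $\Q$-twisted bundle $E\tw{B}$ has Chern
roots $x_i+B$, where the $x_i$ are those of $E$. It is nef (respectively,
ample) if $c_1(\OO(1))+B$ is nef (respectively, ample) on the bundle
$\PP(E)$ of rank one quotients. Nefness is preserved by pullbacks,
quotients, extensions and determinants.

\item For a nef $\Q$-divisor $A$ with $A^n>0$ we write
$\mu_A(E)=c_1(E)A^{n-1}/(A^n\rk E)$, and $\mu^+_A(E)$ is the supremum of
$\mu_A$ over the non-zero subsheaves of $E$. On a curve we use the
ordinary slope $\mu=\deg/\rk$ and the corresponding $\mu^+$. For a bundle
$W$ on a curve in characteristic $p$,
\[
\overline\mu^+(W):=\sup_{e\ge0}\ p^{-e}\mu^+(F^{e*}W).
\]

\item Let $A$ be an ample $\Q$-divisor. An \emph{$A$-flag} is a chain
$X=X_n\supset\cdots\supset X_1=C$ of smooth connected subvarieties, cut out
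successively by members of a very ample linear system $|NA|$.
\end{enumerate}

\section{Preliminaries}
\label{section1}
\subsection{Stability in characteristic zero}
Let $X$ be defined over $\C$. We use the following known results.

\begin{thm}
\label{known}
\begin{enumerate}[(i)]
\item {\rm(\cite[Theorem 7.3.1]{HL})} If $H$ is ample and $E$ is
$\mu_H$-semistable, then $\Delta(E)H^{n-2}\ge0$.
\item {\rm(\cite[Theorem 7.1.1]{HL})} If $A$ is ample and $E$ is a vector
bundle, then a general $A$-flag with $N$ large and divisible satisfies
$\mu^+(E|_C)=\mu_A^+(E)\,(A\cdot C)$.
\item {\rm(\cite[Theorem C]{GT})} If $D$ is a reduced simple normal
crossing divisor and $K_X+D$ is nef and big, then $\Omega_X(\log D)$ is
semistable with respect to $K_X+D$.
\item {\rm(\cite{Yau})} If $K_X$ is ample and
$\Delta(\OO\oplus\Omega_X)K_X^{n-2}=0$, then $X$ is a ball quotient, that
is, its universal cover is the unit ball in $\C^n$.
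\end{enumerate}
\end{thm}

Here (ii) is Flenner's restriction theorem applied to the
Harder-Narasimhan (H-N for short) factors of $E$. In the opposite direction
to (iv), the Chern forms of the Bergman metric show that a ball quotient
has $c(\Omega_X)=(1+K_X/(n+1))^{n+1}$ in $H^*(X,\Q)$.

\begin{lem}
\label{limit}
In the situation of Theorem \ref{known} {\rm(iii)}, put $K=K_X+D$ and
$\Omega=\Omega_X(\log D)$, and let $A_0$ be an ample divisor. Then
$\mu^+_{K+\ep A_0}(\Omega)\to 1/n$ as $\ep\to0^+$.
\end{lem}
\begin{proof}
Embed $\Omega$ in a sum of copies of $\OO(NA_0)$. If $S\subset\Omega$ has
rank $\rho>0$ then $\rho NA_0-c_1(S)$ is effective. So
$c_1(S)K^{n-1-j}A_0^j\le\rho NK^{n-1-j}A_0^{j+1}$ for $j\ge1$, while
$c_1(S)K^{n-1}\le\rho K^n/n$ by semistability. Hence
$\mu^+_{K+\ep A_0}(\Omega)\le 1/n+O(\ep)$. Taking $S=\Omega$ gives the
lower bound.
\end{proof}

\subsection{Connections on curves}
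Let $C$ be a smooth projective curve with a reduced divisor $D$, possibly
empty, and put $\delta=\max\{0,\deg\Omega_C(D)\}$. The next lemma is
standard (see \cite{SB,SunX}).

\begin{lem}
\label{gap}
Let $W$ be a vector bundle of rank $r$ on $C$.
\begin{enumerate}[(i)]
\item If $\nabla:W\to W\otimes\Omega_C(D)$ is a connection, then there is a
$\nabla$-invariant subbundle $S\ne0$ with $\mu^+(W)\le\mu(S)+(r-1)\delta$.
\item In characteristic $p$ we have $\mu^+(F^*W)\le p\mu^+(W)+(r-1)\delta$
and
\[
\overline\mu^+(W)\le\mu^+(W)+\frac{(r-1)\delta}{p-1}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $W_1\subset\cdots\subset W_l=W$ be the H-N filtration, with factors
of slopes $\mu_1>\cdots>\mu_l$. Let $i$ be the first index with
$\mu_i-\mu_{i+1}>\delta$, or $i=l$ if there is none. The $\OO$-linear map
$W_i\to (W/W_i)\otimes\Omega_C(D)$ induced by $\nabla$ vanishes for slope
reasons. So $S=W_i$ is invariant, and
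$\mu(S)\ge\mu_i\ge\mu_1-(r-1)\delta$.

(ii) Apply (i) to the canonical connection on $F^*W$. By Cartier descent
(see \cite[Theorem 5.1]{Katz}) an invariant subbundle is the pullback of a
subbundle of $W$. This gives the first inequality, and the second follows
by iterating it.
\end{proof}

\section{Representations of $\GL(r)$ and Characteristic Classes}
\label{section2}

Fix $r\ge2$. A \emph{weight} is a sequence of rational numbers
$\lambda=(\lambda_1\ge\cdots\ge\lambda_r\ge0)$ with $\sum\lambda_i=1$. It
is \emph{scalar} if all the $\lambda_i$ are equal. Partitions are assumed
to have at most $r$ parts, and we put
$[r]_\nu=\prod_{i=1}^r(\nu_i+r-i)!/(r-i)!$.

\begin{defn}
For a weight $\lambda$ and a $\Q$-twisted bundle $E$ of rank $r$, let
\[
\varphi^\lambda_k(E)=k!\sum_{|\nu|=k}\frac{s_\nu(\lambda)}{[r]_\nu}\,s_\nu(E).
\]
\end{defn}

These are the coefficients in the character expansion of the
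Harish-Chandra--Itzykson--Zuber integral (see \cite{IZ}). We need their
interpretation in terms of Schur powers.

Let $W$ be a bundle of rank $r$ on $X$, in any characteristic, and set
$\lambda_{r+1}=0$. Let $\pi:P\to X$ be the bundle of partial flags of
quotients $Q_j$ of $W$, where $\rk Q_j=j$ and $j$ runs over the indices
with $\lambda_j>\lambda_{j+1}$. The $\Q$-divisor
\[
\xi=\sum_j(\lambda_j-\lambda_{j+1})\,c_1(Q_j)
\]
is $\pi$-ample. Since $\sum_j j(\lambda_j-\lambda_{j+1})=1$, the class
$\xi+\pi^*B$ is nef whenever $W\tw{B}$ is nef. For $m$ large and divisible,
$\OO(m\xi)$ has no higher cohomology on the fibres of $\pi$. So
\[
G_m:=\pi_*\OO(m\xi)
\]
is a vector bundle whose formation commutes with base change. Its rank
$R_m$ is asymptotic to a positive multiple of $m^{\dim P-n}$.

\begin{prop}
\label{char}
We have
\[
\frac{\ch_k(G_m)}{R_m}=\frac{m^k}{k!}\,\varphi^\lambda_k(W)+O(m^{k-1})
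\quad\text{and}\quad
\varphi^\lambda_k(W\tw{B})=\sum_{j=0}^k\binom kj\varphi^\lambda_j(W)B^{k-j}.
\]
\end{prop}
\begin{proof}
Let $x_1,\ldots,x_r$ be the Chern roots of $W$ and put
$l_i=m\lambda_i+r-i$. Weyl's formula for the push-forward in $K$-theory,
which does not depend on the characteristic, gives
\[
\ch(G_m)=s_{m\lambda}(e^{x_1},\ldots,e^{x_r})
=\frac{\det(e^{l_ix_j})}{\prod_{i<j}(e^{x_i}-e^{x_j})},\qquad
R_m=\frac{\prod_{i<j}(l_i-l_j)}{\prod_i(r-i)!}.
\]
Expand the exponentials and apply the Cauchy-Binet formula to get
\[
\det(e^{l_ix_j})=\sum_\nu
\frac{\det(l_i^{\nu_j+r-j})\det(x_i^{\nu_j+r-j})}{\prod_j(\nu_j+r-j)!}.
\]
Therefore
\[
\frac{\ch(G_m)}{R_m}=\prod_{i<j}\frac{x_i-x_j}{e^{x_i}-e^{x_j}}\cdot
\sum_\nu\frac{s_\nu(l)\,s_\nu(x)}{[r]_\nu}.
\]
The first factor has constant term $1$ and is independent of $m$, and
$s_\nu(l)=m^{|\nu|}s_\nu(\lambda)+O(m^{|\nu|-1})$. This proves the first
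formula, as an identity in the formal variables $x_i$. Replacing each $x_i$
by $x_i+B$ multiplies $s_{m\lambda}(e^x)$ by $e^{mB}$, which gives the
second.
\end{proof}

\begin{exmp}
\label{classes}
For $\lambda=(1,0,\ldots,0)$ and
$\lambda'=\frac1{r-1}(1,\ldots,1,0)$ we have
\[
\varphi^\lambda_k(E)=\binom{r+k-1}{k}^{-1}s_k(E),\qquad
\varphi^{\lambda'}_k(E)=(r-1)^{-k}\varphi^\lambda_k(\Lambda^{r-1}E).
\]
The second formula holds because $s_{(m,\ldots,m,0)}$ is the character of
the $m$-th symmetric power of $\Lambda^{r-1}$. For any weight $\lambda$ we
have $\varphi^\lambda_0=1$ and $\varphi^\lambda_1=c_1/r$. Put
$q=\sum\lambda_i^2$. Then $s_{(2)}(\lambda)=(1+q)/2$ and
$s_{(1,1)}(\lambda)=(1-q)/2$, so
\begin{equation}
\label{deg2}
\varphi^\lambda_2(E)=\frac{c_1(E)^2}{r^2}-\frac{rq-1}{r^2(r^2-1)}\,\Delta(E).
\end{equation}
Here $rq>1$ unless $\lambda$ is scalar.
\end{exmp}

\section{Relation of Admissible Sequences to the B-G and M-Y Inequalities}
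\label{section3}
\subsection{Two results in characteristic $p$}
In this subsection the ground field $\Bbbk$ is uncountable and
algebraically closed of characteristic $p>0$.

\begin{thm}
\label{key}
There is a constant $M$, depending only on $n$, with the following
property. Let $A$ be an ample $\Q$-divisor on $X$, let $C$ be the curve of
an $A$-flag, and let $W$ be a vector bundle of rank $r$. Suppose that
$a,b\in\Q$ satisfy $a+b>0$, that $W\tw{aA}$ is nef, and that
$\overline\mu^+(W|_C)\le b\,(A\cdot C)$. Then for every weight $\lambda$
the numbers
\[
\sigma_k=\frac{\varphi^\lambda_k(W\tw{aA})\,A^{n-k}}{(a+b)^kA^n}
\]
satisfy
\begin{enumerate}[(i)]
\item $1=\sigma_0\ge\sigma_1\ge\cdots\ge\sigma_n\ge0$, and
\item $\sigma_{k-1}(\sigma_{k-2}-\sigma_k)^2\le M(\sigma_{k-1}-\sigma_k)$
for $3\le k\le n$.
\end{enumerate}
\end{thm}

\begin{note}
\label{adm}
Call a real sequence $(\sigma_0,\ldots,\sigma_n)$ \emph{admissible} if it
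satisfies (i) and (ii). A limit of admissible sequences is admissible. If
an admissible sequence has $\sigma_{k-1}=\sigma_k>0$ for some $k\ge2$, then
$\sigma_1=\sigma_2$, by (ii) and descending induction on $k$.
\end{note}

\begin{thm}
\label{ext}
Let $D$ be a reduced simple normal crossing divisor on $X$ such that
$(X,D)$ lifts to a simple normal crossing pair over $W_2(\Bbbk)$, and put
$\Omega=\Omega_X(\log D)$. Let $C$ be the curve of an $A$-flag. Assume that
$C$ is transverse to $D$ and that $\mu^+(\Omega|_C)\ge0$. Then there is an
extension $0\to\OO\to V\to F^*\Omega\to0$ on $X$ with
\[
\overline\mu^+(V|_C)\le\frac{np}{n+1}\,\mu^+(\Omega|_C)+3n\delta,
\qquad\text{where }\delta=\max\{0,\deg\Omega_C(D|_C)\}.
\]
\end{thm}

These two theorems are proved in Sections \ref{section4} and
\ref{section5}. First we derive the inequalities from them.

\subsection{The inequalities}
For the rest of this section $X$ is defined over $\C$.

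\begin{note}
\label{spread}
Suppose we are given a bundle $E$, an ample $\Q$-twist of $E$, an $A$-flag,
and a simple normal crossing divisor transverse to its curve $C$. These
data, and the H-N filtration of $E|_C$, are defined over a finitely
generated subring of $\C$, which we may take to be smooth over $\Z$.
Ampleness and semistability are open conditions. So after localizing the
ring, all the properties just listed hold on every geometric fibre, with
the same intersection numbers and the same value of $\mu^+(E|_C)$. The
closed points have arbitrarily large residue characteristic, and by
smoothness their fibres lift to $W_2$. By a \emph{reduction modulo $p$} we
mean such a fibre, extended to an uncountable algebraically closed field.
\end{note}

\begin{thm}
\label{BG}
Let $H$ be ample and let $E$ be a $\mu_H$-semistable vector bundle of rank
$r\ge2$. Let $a\in\Q$ be such that $\bE=E\tw{aH}$ is nef, and put
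$\mu=\mu_H(E)+a$. Then for every weight $\lambda$ and $2\le k\le n$,
\[
0\ \le\ \varphi^\lambda_k(\bE)H^{n-k}\ \le\
\mu\,\varphi^\lambda_{k-1}(\bE)H^{n-k+1}.
\]
If $\lambda$ is not scalar and the last two terms are equal and non-zero
for some $k$, then $\Delta(E)H^{n-2}=0$ and $c_1(E)$ is numerically
proportional to $H$.
\end{thm}
\begin{proof}
We have $\mu\ge0$ because $\bE$ is nef. We may assume $\mu>0$, since the
case $\mu=0$ follows by increasing $a$ slightly and passing to the limit.

Fix a rational $\ep>0$, so that $E\tw{(a+\ep)H}$ is ample. Choose an
$H$-flag as in Theorem \ref{known} (ii) and reduce modulo $p$. For large
$p$, Lemma \ref{gap} (ii) gives
$\overline\mu^+(E|_C)\le(\mu_H(E)+\ep)(H\cdot C)$ on the reduction. By
Theorem \ref{key} the sequence
$\varphi^\lambda_k(\bE\tw{\ep H})H^{n-k}/((\mu+2\ep)^kH^n)$ is admissible.
Letting $\ep\to0$, so is
$\sigma_k=\varphi^\lambda_k(\bE)H^{n-k}/(\mu^kH^n)$. This proves the
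inequalities.

In the case of equality, Note \ref{adm} gives $\sigma_2=\sigma_1=1$. By
\eqref{deg2} this says
\[
\left(\frac{c_1(\bE)}r-\mu H\right)^2H^{n-2}
=\frac{rq-1}{r^2(r^2-1)}\,\Delta(E)H^{n-2}.
\]
The right hand side is non-negative by Theorem \ref{known} (i). By the
Hodge index theorem the left hand side is negative unless
$c_1(\bE)\equiv r\mu H$. The result follows.
\end{proof}

\begin{exmp}
Suppose that $c_1(E)$ is numerically proportional to $H$, and write
$\ch^B=e^{-B}\ch$ with $B=c_1(E)/r$. For $\lambda=(1,0,\ldots,0)$ and $k=3$
the theorem reads
\[
H^{n-3}\ch_3^B(E)\ \le\ -\frac{(r+2)\mu}{3}\,H^{n-2}\ch_2^B(E).
\]
No term depending on $X$ appears. Equality holds for projectively flat
bundles, such as simple semi-homogeneous bundles on abelian varieties. For
$r\ge3$ it also holds for $T_{\PP^r}(-1)$ with $a=0$, as $s_2=s_3=0$ for
this bundle. Since this bundle has $\ch_2^B\ne0$, the constant $(r+2)/3$
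cannot be lowered.
\end{exmp}

\begin{thm}
\label{logthm}
Let $D$ be a reduced simple normal crossing divisor, possibly empty, such
that $K=K_X+D$ is nef and big, and put $\Omega=\Omega_X(\log D)$. Let
$a\in\Q_{\ge0}$ be such that $\Omega\tw{aK}$ is nef, and let
$\bE=(\OO\oplus\Omega)\tw{aK}$. Then for every weight $\lambda$ of length
$n+1$ and $2\le k\le n$,
\[
0\ \le\ \varphi^\lambda_k(\bE)K^{n-k}\ \le\
\left(a+\frac1{n+1}\right)\varphi^\lambda_{k-1}(\bE)K^{n-k+1}.
\]
If $\lambda$ is not scalar and the last two terms are equal and non-zero
for some $k$, then $\left(2(n+1)c_2(\Omega)-nK^2\right)K^{n-2}=0$.
\end{thm}
\begin{proof}
Fix an ample divisor $A_0$ and a rational $\ep>0$, and put
\[
A=K+\ep A_0,\qquad a_\ep=a+\ep,\qquad
b_\ep=\frac n{n+1}\,\mu_A^+(\Omega)+\ep .
\]
Then $\Omega\tw{a_\ep A}$ is ample and $\mu^+_A(\Omega)>0$. Choose an
$A$-flag as in Theorem \ref{known} (ii) whose curve $C$ is transverse to
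$D$. Reduce modulo $p$, and let $V$ be the extension given by Theorem
\ref{ext}.

The twist $V\tw{pa_\ep A}$ is nef, being an extension of
$F^*(\Omega\tw{a_\ep A})$ by $\OO\tw{pa_\ep A}$. The number $\delta$ does
not depend on $p$, so $\overline\mu^+(V|_C)\le pb_\ep(A\cdot C)$ for large
$p$. Hence Theorem \ref{key} applies to $V$ with the constants $pa_\ep$ and
$pb_\ep$. The Chern roots of $V$ are $p$ times those of
$\OO\oplus\Omega$. So the powers of $p$ cancel, and the sequence
\[
\frac{\varphi^\lambda_k\left((\OO\oplus\Omega)\tw{a_\ep A}\right)A^{n-k}}
{(a_\ep+b_\ep)^kA^n}
\]
is admissible. By Lemma \ref{limit}, $a_\ep+b_\ep$ tends to
$\mu:=a+1/(n+1)$ as $\ep\to0$. Therefore
$\sigma_k=\varphi^\lambda_k(\bE)K^{n-k}/(\mu^kK^n)$ is admissible, which
gives the inequalities.

We have $\varphi^\lambda_1(\bE)=\mu K$. So in the case of equality Note
\ref{adm} gives $\sigma_2=\sigma_1=1$, and then
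$\Delta(\OO\oplus\Omega)K^{n-2}=0$ by \eqref{deg2}.
\end{proof}

\begin{rem}
If $K$ is ample then a suitable $a$ always exists. For example, $a=2$ works
when $D=0$ and $K_X$ is very ample, because $\Omega_{\PP^N}(2)$ is globally
generated.
\end{rem}

The case $D=0$, $a=0$ is our main result.

\begin{thm}
\label{main}
Let $X$ be a smooth complex projective variety of dimension $n\ge2$ with
ample canonical class $K$ and nef cotangent bundle. Then for $2\le k\le n$,
\[
k(n+1)\,s_k(\Omega_X)K^{n-k}\ \le\ (n+k)\,s_{k-1}(\Omega_X)K^{n-k+1}.
\]
More generally, for every non-scalar weight $\lambda$ of length $n+1$,
\[
(n+1)\,\varphi^\lambda_k(\OO\oplus\Omega_X)K^{n-k}\ \le\
\varphi^\lambda_{k-1}(\OO\oplus\Omega_X)K^{n-k+1}.
\]
Equality holds in any one of these inequalities if and only if $X$ is a
ball quotient or both sides are zero.
\end{thm}
\begin{proof}
The second inequality is Theorem \ref{logthm}. By Example \ref{classes},
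the first is the case $\lambda=(1,0,\ldots,0)$. If equality holds with
non-zero sides, then $X$ is a ball quotient by Theorems \ref{logthm} and
\ref{known} (iv). Conversely, on a ball quotient $\OO\oplus\Omega_X$ has
the rational Chern classes of $\OO^{\oplus(n+1)}\tw{K/(n+1)}$. So
$\varphi^\lambda_k=(K/(n+1))^k$ by Proposition \ref{char}, and equality
holds.
\end{proof}

When $\Omega_X$ is ample the numbers $s_k(\Omega_X)K^{n-k}$ are positive.
So in that case equality in any single one of the Segre inequalities
characterizes ball quotients.

\begin{cor}
\label{three}
Let $X$ be as in Theorem \ref{main} with $n=3$. Then
\[
K^3-60\,\chi(\omega_X)\ \le\ -e(X)\ \le\ 36\,\chi(\omega_X)-\tfrac12K^3.
\]
The first inequality is an equality exactly for ball quotients. The second
is an equality exactly when $X$ is a ball quotient or
$K^3=24\chi(\omega_X)$.
\end{cor}
\begin{proof}
Write $c_2=c_2(X)$ and $e=e(X)$, so that $Kc_2=24\chi(\omega_X)$. The
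bundle $E=\OO\oplus\Omega_X$ has $s_2=K^2-c_2$ and $s_3=K^3-2Kc_2-e$. The
second inequality is $2s_3\le Ks_2$.

The bundle $\Lambda^3E\cong E^*\otimes\omega_X$ has Segre classes
$s_2'=6K^2-c_2$ and $s_3'=10K^3-4Kc_2+e$. By Example \ref{classes}, the
weight $\frac13(1,1,1,0)$ gives $2s_3'\le3Ks_2'$, which is the first
inequality. Finally $Ks_2'=5K^3+Ks_2>0$, so the cases of equality follow
from Theorem \ref{main}.
\end{proof}

\begin{exmp}
\label{sharp}
Attach to each $X$ as in Theorem \ref{main} the point
$(s_jK^{n-j}/K^n)_{2\le j\le n}\in\R^{n-1}$. Let $X$ be a smooth complete
intersection of $c\ge1$ members of a very ample system $|L|$ on an abelian
variety of dimension $n+c$. Then $\sum s_j=(1+L)^c$, so $s_jK^{n-j}$ is
positive for $j\le c$ and zero for $j>c$. Hence the points for
$c=1,\ldots,n-1$ and the point of a ball quotient are affinely independent.
All of them except $c=n-1$ give equality for $k=n$. So the inequality for
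$k=n$ defines a facet of the closed convex hull of all such points.
\end{exmp}

\begin{exmp}
\label{sextic}
A smooth sextic in $\PP^4$ has $K^3=6$, $\chi(\omega_X)=4$ and $e=-516$.
It violates the second inequality of Corollary \ref{three}. So the nefness
of $\Omega_X$ cannot be dropped from Theorem \ref{main}.
\end{exmp}

\section{Growth of Sections of Schur Powers}
\label{section4}
In this section we prove Theorem \ref{key}. We begin with the growth
estimate. It holds for any vector bundle in any characteristic. The proof
combines a passage to initial terms, as in the theory of Okounkov bodies,
with the double counting used in Sperner theory.

\begin{prop}
\label{growth}
Let $Z$ be a smooth projective variety of dimension $k\ge1$ with a very
ample line bundle $\OO(1)$. Let $C\subset Z$ be a curve which is the
complete intersection of $k-1$ members of $|\OO(1)|$. Let $G$ be a vector
bundle on $Z$ with $H^0(C,G(-e-1)|_C)=0$ for some $e\in\Z$. Then
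\[
h^0(Z,G(d))\Big/\binom{d+e+k}{k}
\]
is a non-decreasing function of the integer $d\ge-e$.
\end{prop}
\begin{proof}
After twisting $G$ we may assume $e=0$. Let $z_2,\ldots,z_k$ be the
equations of $C$, and choose sections $z_0,z_1$ of $\OO(1)$ with no common
zero on $C$. Then $f=(z_0:\cdots:z_k):Z\to\PP^k$ is finite and flat, so
$\GG=f_*G$ is a vector bundle, of rank $\rho$ say. The curve $C$ is the
preimage of a line through $o=(1:0:\cdots:0)$, and $\GG(-1)$ has no
sections on this line. By semicontinuity it has none on a general line
through $o$. So a section of $\GG(d)$ vanishing to order greater than $d$
at $o$ is zero on such lines, and hence is zero.

Trivialize $\GG$ near $o$. For a section $s\ne0$ of $\GG(d)$, expand
$s/z_0^d$ as a $\rho$-tuple of power series in the $z_i/z_0$. Its terms are
indexed by pairs $(\alpha,j)\in\N^k\times\{1,\ldots,\rho\}$. Order these
pairs first by $|\alpha|$ and then lexicographically, and let $(\alpha,j)$
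be the least one that occurs in $s$. We have just seen that
$|\alpha|\le d$. Attach to $s$ the pair
\[
(\beta,j),\qquad \beta=(d-|\alpha|,\alpha_1,\ldots,\alpha_k)\in\N^{k+1},
\]
and let $\Gamma_d$ be the set of pairs obtained in this way. By Gaussian
elimination $|\Gamma_d|=h^0(Z,G(d))$.

Let $u_0,\ldots,u_k$ be the standard basis of $\Z^{k+1}$. The pair attached
to $z_is$ is $(\beta+u_i,j)$. So for each $0\le i\le k$, addition of $u_i$
is an injection $\Gamma_d\to\Gamma_{d+1}$. Therefore
\[
(d+k+1)|\Gamma_d|=\sum_{i=0}^k\sum_{(\beta,j)\in\Gamma_d}(\beta_i+1)
\ \le\ \sum_{i=0}^k\sum_{(\gamma,j)\in\Gamma_{d+1}}\gamma_i
=(d+1)|\Gamma_{d+1}|,
\]
which is the assertion.
\end{proof}

From now on we are in the setting of Theorem \ref{key}, and $P$, $\xi$,
$G_m$ and $R_m$ are as in Section \ref{section2}. Replacing $(A,a,b)$ by
$(NA,a/N,b/N)$ changes neither the hypotheses nor the $\sigma_k$. So we may
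assume that the flag is cut out by members of $|A|$, and we write
$\OO(1)=\OO(A)$. The integer $m$ runs through the large factorials.

\begin{lem}
\label{curve}
We have $H^0(C,G_m(-mb-1)|_C)=0$.
\end{lem}
\begin{proof}
Let $s$ be a section of $\OO(m\xi)\otimes\pi^*\OO(-mb-1)$ on $\pi^{-1}(C)$,
and let $y\in\pi^{-1}(C)$ be a closed point. We show that $s(y)=0$.

Let $g$ be the genus of $C$ and put $\beta=bA^n$. Let $f:C'\to C$ be the
$e$-th iterate of Frobenius, regarded as a $\Bbbk$-morphism, so that
$\mu^+(f^*W)\le p^e\beta$. Let $L$ be a line bundle on $C'$ of degree
$\lfloor p^e\beta\rfloor+2g$. For any $x\in C'$, the line bundle
$L(-x)\otimes\omega_{C'}^{-1}$ has degree greater than $p^e\beta$, so
\[
H^1(f^*W^*\otimes L(-x))^*\cong
\Hom(L(-x)\otimes\omega_{C'}^{-1},f^*W)=0 .
\]
Hence $f^*W^*\otimes L$ is globally generated.

Choose $r$ sections of it whose values at the point over $\pi(y)$ form a
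basis adapted to the flag $y$. They define an injection
$f^*W\to L^{\oplus r}$. The image of $f^*W$ in the first $j$ summands is a
quotient bundle of rank $j$ and of degree at most $j\deg L$. These
quotients define a lift $\widetilde f:C'\to P$ of $f$ which passes through
$y$ and satisfies $\deg\widetilde f^*\xi\le\deg L$. So $\widetilde f^*s$ is
a section of a line bundle of degree at most
\[
m(p^e\beta+2g)-p^e(mb+1)A^n=2gm-p^eA^n .
\]
This is negative for large $e$, and so $s(y)=0$.
\end{proof}

Put $c=a+b$, and let $X_0\subset C$ be a member of $|\OO_C(1)|$. For
$0\le k\le n$ define the function $h^i_{k,m}$ on $[-1,1]$ by
\[
h^i_{k,m}(t)=\frac{k!\;h^i\left(X_k,G_m(d)|_{X_k}\right)}{R_m\,(mc)^kA^n}
\qquad\text{whenever } d=m(a+ct)\in\Z,
\]
and by linear interpolation elsewhere. Also put
\[
P_k(t)=\sum_{j=0}^k\binom kj\sigma_jt^{k-j}.
\]

\begin{prop}
\label{table}
Along a subsequence of $m$, the functions $h^i_{k,m}$ converge uniformly to
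continuous functions $h^i_k\ge0$. These have the following properties:
\begin{enumerate}[(i)]
\item $\sum_i(-1)^ih^i_k=P_k$;
\item $h^i_k(t)=0$ for $i>0$ and $t\ge0$;
\item $h^0_k(t)/(1+t)^k$ is non-decreasing on $(-1,1]$;
\item $h^i_k(-\ep)\le k\int_{-\ep}^0h^{i-1}_{k-1}(t)\,dt$ for $i,k\ge1$ and
$0\le\ep\le1$; and
\item $h^0_k(-\ep)\,h^0_k(\ep)\le h^0_k(0)^2$ for $k\ge1$ and
$0\le\ep\le1$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\xi_t=\xi+(a+ct)\pi^*A$. The class $\xi_0$ is nef and $\xi_t$ is
ample for $t\gg0$, so $\xi_t$ is ample for all $t>0$. By Serre vanishing on
$\pi^{-1}(X_k)$, for each rational $0<t\le 1$ and each $i>0$ we have
$h^i_{k,m}(t)=0$ when $m$ is large. By Riemann-Roch and Proposition
\ref{char}, $\sum_i(-1)^ih^i_{k,m}$ converges to $P_k$.

Consider the exact sequences
\begin{equation}
\label{res}
0\to G_m(d-1)|_{X_k}\to G_m(d)|_{X_k}\to G_m(d)|_{X_{k-1}}\to0 .
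\end{equation}
They show that $h^i_{k,m}$ is Lipschitz with constant
$k\max_t\sum_jh^j_{k-1,m}(t)$. The values $h^i_{k,m}(1)$ are bounded by the
previous paragraph, and $h^0_{0,m}=1$. By induction on $k$, the functions
$h^i_{k,m}$ are therefore uniformly bounded and uniformly Lipschitz. The
Arzel\`a-Ascoli theorem gives the subsequence, and (i) and (ii) follow.

For (iii), Lemma \ref{curve} allows us to apply Proposition \ref{growth} to
$G_m|_{X_k}$ with $e=mb$. Here $d+e=mc(1+t)$, and we pass to the limit.

For (iv), the sequence \eqref{res} gives
\[
h^i(X_k,G_m(d-1))\le h^i(X_k,G_m(d))+h^{i-1}(X_{k-1},G_m(d)).
\]
Sum this over $m(a-c\ep)<d\le ma$, pass to the limit, and use $h^i_k(0)=0$.

For (v), recall that over $\Bbbk$ the volume of a divisor is a limit, and
that it is log-concave on the big cone (see \cite[Theorem 2.3 and Corollary
4.12]{LM}). So for rational $t$ the number $h^0_k(t)$ is a fixed positive
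multiple of the volume of $\xi_t$ on $\pi^{-1}(X_k)$. If $\xi_{-\ep}$ is
not big there, then (v) is trivial. Otherwise it follows from
log-concavity. The case of real $\ep$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We refer to the parts of Proposition \ref{table} by their numbers. By (i)
and (ii), $h^0_k=P_k$ on $[0,1]$. In particular $\sigma_k=h^0_k(0)\ge0$. By
(iii), the derivative of $P_k(t)/(1+t)^k$ at $t=0$ is non-negative. This
derivative is $k(\sigma_{k-1}-\sigma_k)$, and so the first assertion holds.

For the second, fix $k\ge3$ and put $\sigma=\sigma_{k-1}$. We may assume
$\sigma>0$. Below $0\le\ep\le1$, and the constants implied by $O(\cdot)$
depend only on $n$. By (iii), $h^0_j(-\ep)\le\sigma_j\le1$ for all $j$. So
(iv) and induction on $i$ give
\begin{equation}
\label{rough}
h^i_j(-\ep)\le\binom ji\ep^i .
\end{equation}
We improve this for $h^1_{k-1}$ and $h^2_k$. Put $u=(k-1)\sigma_{k-2}\ep$.
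Then $h^0_{k-1}(\ep)=P_{k-1}(\ep)\ge\sigma+u$, so (v) gives
\[
h^0_{k-1}(-\ep)\le\frac{\sigma^2}{\sigma+u}\le\sigma-u+\frac{u^2}\sigma .
\]
On the other hand $P_{k-1}(-\ep)=\sigma-u+O(\ep^2)$. From (i) and
\eqref{rough} we obtain
\[
h^1_{k-1}(-\ep)=h^0_{k-1}(-\ep)-P_{k-1}(-\ep)+O(\ep^2)\le O(\ep^2/\sigma).
\]
Then $h^2_k(-\ep)=O(\ep^3/\sigma)$ by (iv). Using (i), \eqref{rough} and
(iii) once more,
\[
P_k(-\ep)\le h^0_k(-\ep)+O(\ep^3/\sigma)\le(1-\ep)^k\sigma_k+O(\ep^3/\sigma).
\]
Expanding both sides to second order gives
\[
\binom k2\ep^2(\sigma_{k-2}-\sigma_k)\le
k\ep(\sigma_{k-1}-\sigma_k)+O(\ep^3/\sigma).
\]
Since $k\le\binom k2$, there is a constant $M_0\ge1$, depending only on
$n$, such that
\[
\ep(\sigma_{k-2}-\sigma_k)\le(\sigma_{k-1}-\sigma_k)+M_0\ep^2/\sigma
\qquad\text{for } 0\le\ep\le1 .
\]
Take $\ep=\sigma(\sigma_{k-2}-\sigma_k)/(2M_0)$. This gives the second
assertion with $M=4M_0$.
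\end{proof}

\section{The Extension Given by Local Liftings of Frobenius}
\label{section5}
It remains to prove Theorem \ref{ext}, whose notation we keep.

Cover the lifting of $X$ by affine open sets $\widetilde U_\alpha$ with
\'etale coordinates $\widetilde x_1,\ldots,\widetilde x_n$ in which the
components of the lifted divisor are coordinate hyperplanes. Let
$\widetilde F_\alpha$ be the lifting of $F$ to $\widetilde U_\alpha$ which
acts on $W_2(\Bbbk)$ by its Frobenius and sends $\widetilde x_i$ to
$\widetilde x_i^{\,p}$. Dividing $d\widetilde F_\alpha$ and
$\widetilde F_\beta-\widetilde F_\alpha$ by $p$ gives $\OO$-linear maps
\[
\zeta_\alpha:F^*\Omega\to\Omega\ \text{ on } U_\alpha,\qquad
h_{\alpha\beta}:F^*\Omega\to\OO\ \text{ on } U_\alpha\cap U_\beta .
\]
They satisfy
\begin{equation}
\label{DIformulas}
\begin{gathered}
\zeta_\alpha(1\otimes dx_i)=x_i^{p-1}dx_i,\qquad
h_{\alpha\beta}+h_{\beta\gamma}=h_{\alpha\gamma},\\
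(\zeta_\beta-\zeta_\alpha)(1\otimes\omega)
=d\left(h_{\alpha\beta}(1\otimes\omega)\right)
\end{gathered}
\end{equation}
for all local sections $\omega$ of $\Omega$ (see \cite[Sections 2 and
4.2]{DI} or \cite[\S\S9, 10]{EV}).

Define $V$ by gluing the bundles $(\OO\oplus F^*\Omega)|_{U_\alpha}$, where
a section $(f,\eta)$ over $U_\alpha$ is identified with
$(f-h_{\alpha\beta}(\eta),\eta)$ over $U_\beta$. It is an extension of
$F^*\Omega$ by $\OO$. Let $\nabla^{\rm can}$ be the canonical connection on
$F^*\Omega$, for which the sections $1\otimes\omega$ are flat. By the last
formula in \eqref{DIformulas}, the operators
\[
\nabla(f,\eta)=\left(df+\zeta_\alpha(\eta),\ \nabla^{\rm can}\eta\right)
\]
glue to a connection $\nabla:V\to V\otimes\Omega$. Up to a sign convention,
$(V,\nabla)$ is the inverse Cartier transform of the Higgs bundle
$\OO\oplus\Omega$ (see \cite{OV,LSZ}), but we only need the formulas above.

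As $C$ is transverse to $D$, the connection restricts to
$V|_C\to V|_C\otimes\Omega_C(D|_C)$, and we have an exact sequence
\[
0\to N^*\to\Omega|_C\to\Omega_C(D|_C)\to0 .
\]
The conormal bundle $N^*$ is a sum of line bundles of negative degree,
because $C$ is a complete intersection of ample divisors.

\begin{lem}
\label{inv}
Let $S\ne0$ be a $\nabla$-invariant subbundle of $V|_C$. Then either
$\OO_C\subset S$ or $\deg S<0$.
\end{lem}
\begin{proof}
Suppose that $\OO_C\not\subset S$. As $S$ is saturated, $S\cap\OO_C=0$. So
$S$ maps isomorphically onto a subsheaf $\overline S\subset F^*\Omega|_C$,
which is invariant under $\nabla^{\rm can}$.

We work at the generic point of $C$, in one chart $U_\alpha$. By Cartier
descent, $\overline S$ is spanned there by flat sections $1\otimes\omega$.
Take one of them, write $\omega=\sum a_i\,dx_i$ with $a_i\in\Bbbk(C)$, and
let $v=(f,1\otimes\omega)$ be its lift to $S$. Then $\nabla v$ lies in
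$S\otimes\Omega_C$, and its second component is zero. So $\nabla v=0$, that
is,
\[
df+\sum_ia_i^p\,x_i^{p-1}dx_i=0\quad\text{in }\Omega_{\Bbbk(C)}.
\]
The Cartier operator of $C$ kills exact forms and sends $a^px^{p-1}dx$ to
$a\,dx$ (see \cite[Theorem 7.2]{Katz}). Applying it shows that the image of
$\omega$ in $\Omega_{\Bbbk(C)}$ is zero.

Hence $\overline S$ is contained in the subbundle $F^*N^*$ at the generic
point, and so everywhere. Every non-zero subsheaf of $F^*N^*$ has negative
degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Put $\tau=\mu^+(F^*\Omega|_C)$. By hypothesis and Lemma \ref{gap} (ii),
\[
0\le\tau\le p\mu^+(\Omega|_C)+n\delta .
\]
Let $S$ be an invariant subbundle of $V|_C$ of rank $1\le\rho\le n+1$. If
$\OO_C\subset S$, then $S/\OO_C$ is a subsheaf of $F^*\Omega|_C$ of rank
$\rho-1$, and so
\[
\mu(S)\le\frac{\rho-1}\rho\,\tau\le\frac n{n+1}\,\tau .
\]
Otherwise $\mu(S)<0$ by Lemma \ref{inv}, and the same bound holds. So
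$\mu^+(V|_C)\le n\tau/(n+1)+n\delta$ by Lemma \ref{gap} (i). Finally Lemma
\ref{gap} (ii) gives
\[
\overline\mu^+(V|_C)\le\mu^+(V|_C)+n\delta
\le\frac{np}{n+1}\,\mu^+(\Omega|_C)+3n\delta . \qedhere
\]
\end{proof}

\end{document}
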